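\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbf C}
\newcommand{\D}{\mathbf D}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\newcommand{\MM}{\mathbf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\hF}{h^{\mathrm F}}
\newcommand{\tmu}{\widetilde\mu}
\newcommand{\eps}{\epsilon}
\newcommand{\SLE}{{\rm SLE}}
\newcommand{\QLE}{{\rm QLE}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\var}{var}

\title{The Growth Exponent of Dielectric Breakdown\\ on Liouville Quantum Gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

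\begin{document}
\maketitle

\begin{abstract}
Does quantum Loewner evolution predict the behavior of the dielectric breakdown model? Miller and Sheffield constructed $\QLE(\gamma^2,\eta)$ along two curves of parameters, as a candidate scaling limit for $\eta$-DBM on a $\gamma$-Liouville quantum gravity surface. At two points of these curves the proposal is backed by exact identities for random planar maps. Elsewhere it rests on a formal scaling calculation.

We prove that this calculation gives the true growth exponent along the whole arc on which $\eta$ is negative. Let $\gamma\in(0,\sqrt{8/3})$, and run $\eta$-DBM in continuous time on the tiling of the plane by dyadic squares of $\gamma$-LQG area about one. We show that the cluster at time $t$ encloses $t^{4+o(1)}$ squares if and only if
\[ \eta=\frac{3\gamma^2}{16}-\frac12 .\]
For this $\eta$ the exponent is stable under arbitrary subpolynomial changes to the growth rates, and the arrival times are determined by the field up to a square root error. The proof compares DBM with a version of $\QLE$ that has a microscopic cutoff and is still exactly stationary.
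\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

In the dielectric breakdown model (DBM) of Niemeyer, Pietronero and Wiesmann \cite{NPW84}, a cluster absorbs a neighboring site with probability proportional to the $\eta$-th power of the electrostatic potential there. The case $\eta=0$ is the Eden model and the case $\eta=1$ is diffusion limited aggregation (DLA).

Miller and Sheffield \cite{MS16} proposed to study $\eta$-DBM on a Liouville quantum gravity (LQG) surface with parameter $\gamma$. They built a candidate scaling limit, $\QLE(\gamma^2,\eta)$, along the two curves
\[ \eta=\frac{3}{\gamma^2}-\frac12\qquad\text{and}\qquad \eta=\frac{3\gamma^2}{16}-\frac12 .\]
At $(\gamma^2,\eta)=(2,1)$ and $(8/3,0)$ they found planar maps on which the discrete model is itself exactly solvable. At the other points they justified the value of $\eta$ by a scaling argument. Our goal is to prove an exact statement about DBM itself on a whole arc of these other points.

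We work on the square tilings used for the simulations in \cite{MS16}. Let $h$ be a whole-plane Gaussian free field (GFF) with zero average on the unit circle, and let $\mu=e^{\gamma h}dz$ be its LQG area measure \cite{DS11}. A {\bf cell} is a maximal closed dyadic square $S$ with $\mu(S)<1$. The cells almost surely form a locally finite tiling of $\C$. A {\bf cluster} is a finite connected union of cells whose complement is connected. For a cluster $K$, let $G_K$ be the Green's function of its complement with pole at infinity, so that $G_K=0$ on $K$ and $G_K(z)=\log|z|+O(1)$ as $z\to\infty$. The {\bf potential} of a cell is
\[ \omega_K(S)=\max_{z\in S}G_K(z).\]
The {\bf $\eta$-DBM} is the following Markov process $(K_t)$. It starts from a single cell containing the origin. Each cell $S\not\subseteq K_t$ that meets $K_t$ is added at rate $\omega_{K_t}(S)^\eta$, and any region that becomes separated from infinity is filled in at once. If infinitely many cells are added in finite time, we set $K_t=\C$ from then on. We write $\#K_t$ for the number of cells in $K_t$, and $T(z)=\inf\{t:z\in K_t\}$.

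\subsection{Background on related models}

\subsubsection{DBM on a lattice}

Kesten \cite{Kes87} proved that a planar DLA cluster with $n$ particles has radius $O(n^{2/3})$. Losev and Smirnov \cite{LS25} extended this bound to DBM for a range of $\eta$. For DLA no matching lower bound is known.

\subsubsection{The Eden model and the LQG metric}

When $\eta=0$, DBM is a form of first passage percolation. On the uniform infinite triangulation, balls of radius $t$ have volume $t^{4+o(1)}$ \cite{Ang03}, and Eden clusters are asymptotic to balls \cite{CLG19}. This is the case $\gamma^2=8/3$, in which $\QLE(8/3,0)$ was used to construct the LQG metric \cite{MS20}. For general $\gamma$ there is a volume growth exponent $d_\gamma$ \cite{DG20} and a continuum metric \cite{GM21}, but the value of $d_\gamma$ is known only for $\gamma^2=8/3$; see \cite{CC26} for recent bounds.

\subsubsection{DLA on random planar maps}

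Gwynne and Pfeffer \cite{GP21} used the exact relation between DLA and loop-erased random walk found in \cite{MS16} to show that $n$ steps of DLA on the spanning-tree-weighted map have diameter $n^{2/d_{\sqrt2}+o(1)}$. This is the earlier result closest in spirit to ours. Mithal \cite{Mit26} bounds the internal diameter of DLA on mated-CRT maps and surveys the area.

\subsubsection{Quantum Loewner evolution}

One approximates $\QLE$ by repeatedly growing a short radial $\SLE$ from a point sampled from a boundary chaos measure. The quantum zipper \cite{She16} shows that this preserves the law of the unexplored surface. Ang and Mithal \cite{AM26} construct a version parameterized by quantum natural time and determine its phases. Dub\'edat and Falconet \cite{DF} study a formal generator for the growth of metric balls. Convergence of DBM to $\QLE$ is not known for any $\eta\ne0$ on the two curves.

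\subsection{Main results}

Throughout the paper we fix $\gamma\in(0,\sqrt{8/3})$ and put
\[ \eta_\gamma=\frac{3\gamma^2}{16}-\frac12\in\left(-\tfrac12,0\right).\]

\begin{theorem}\label{thm::main}
Suppose that $\eta=\eta_\gamma$. Almost surely $K_t$ is bounded for every $t$, and
\[ T(z)=|z|^{\frac12+\frac{\gamma^2}{8}+o(1)}\ \text{ as } z\to\infty,\qquad \#K_t=t^{4+o(1)}\ \text{ as } t\to\infty .\]
The same holds if the rate of each cell $S$ is multiplied by a factor that depends on $h$ and on the past of the process and lies between $(2+r)^{-e(r)}$ and $(2+r)^{e(r)}$. Here $r=\dist(0,S)$, and $e$ is any bounded function tending to zero at infinity.
\end{theorem}

The exponent $4$ characterizes the curve.

\begin{corollary}\label{cor::off}
Almost surely, $\limsup_{t\to\infty}\log\#K_t/\log t<4$ if $\eta>\eta_\gamma$, and $\liminf_{t\to\infty}\log\#K_t/\log t>4$ if $\eta<\eta_\gamma$.
\end{corollary}

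Our last result says that the shape of the cluster comes from the field and not from the randomness of the growth. It answers a discrete form of \cite[Question~9.4]{MS16} on this arc.

\begin{theorem}\label{thm::fluct}
For the $\eta_\gamma$-DBM, almost surely
\[ \big|T(z)-\E[T(z)\mid h]\big|\le T(z)^{1/2+o(1)}\quad\text{as } z\to\infty .\]
\end{theorem}

\subsection{Interpretation}

Theorem~\ref{thm::main} joins two familiar cases. When $\gamma=0$ and $\eta=-1/2$, a round cluster of radius $r$ advances at speed $r^{1/2}$, so its area grows like $t^4$. When $\gamma^2=8/3$ and $\eta=0$, the exponent $4$ is the dimension of the Brownian map. In between, the cluster is driven by a nonlocal rule in a multifractal environment. To our knowledge no exact growth exponent was previously known for DBM on LQG with $\eta\ne0$, apart from the DLA result of \cite{GP21}.

The formal calculation does need a proof. Applied at $\eta=0$, it gives Watabiki's formula for $d_\gamma$ \cite[Section~3.3]{MS16}, which Ding and Goswami showed to be false for small $\gamma$ \cite{DG19}.

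We do not prove that DBM has a scaling limit, or that $\QLE$ is unique. Our exponent concerns the continuous time $t$, and not the number of growth steps. The comparison at the center of the proof needs $\eta<0$, so it does not give an exponent for DLA.

\subsection{Outline}

Section~\ref{sec::scaling} recalls the scaling calculation and explains the idea of the proof. Section~\ref{sec::prelim} collects estimates for the tiling and for the free boundary GFF. In Section~\ref{sec::qle} we construct the truncated $\QLE$. In Section~\ref{sec::compare} we compare it with DBM and prove Theorem~\ref{thm::main} and Corollary~\ref{cor::off}. Theorem~\ref{thm::fluct} is proved in Section~\ref{sec::fluct}, and Section~\ref{sec::questions} lists some open questions.

\section{Scaling exponents}\label{sec::scaling}

Apart from the notation in \eqref{eqn::params}, this section is heuristic and is not used in the proofs. We set
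\begin{equation}\label{eqn::params}
Q=\frac2\gamma+\frac\gamma2,\quad a=\gamma Q,\quad \xi=\frac\gamma4,\quad \kappa=\xi^{-2},\quad b=-\eta_\gamma=1-\xi Q-\xi^2 .
\end{equation}
Thus $2<a<10/3$, $\kappa>6$ and $0<b<1/2$. The exponent of $T(z)$ in Theorem~\ref{thm::main} is $a/4$. The identity for $b$ is \cite[(3.2)]{MS16} with $\alpha=-\xi$ and $\beta=\xi^2$.

Map the unexplored region to the unit disk. A boundary cell whose image has size $y$ has potential of order $y$, and adding it changes the capacity by about $y^2$. So DBM should have a Loewner driving density of order $y^{1-b}$ at that cell.

$\QLE$ is driven by the boundary measure $e^{-\xi h}$. At resolution $y$ its density is of order $y^{1-b}s^{-1/4}$, where $s$ is the typical quantum area of a half-disk of radius $y$. The two densities agree when $s\approx1$, which is the scale of a cell. Multiplying all areas by $s$ slows $\QLE$ by the factor $s^{1/4}$, and this suggests the exponent $4$.

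When $\eta<0$, a larger cluster has smaller potentials and hence larger rates. Two processes whose speeds are comparable at the scale of a cell can therefore be compared at all scales. The difficulty is that a chaos measure has a heavy upper tail. At a fixed time there are cells at which the speed of $\QLE$ is too large by a power, and stationarity alone does not stop them from lining up into a fast route.

We remove these cells by hiding the field below the scale of a cell, and sampling each new $\SLE$ tip from its conditional law given what remains visible. If the visible region can only shrink as the hull grows, then the visible data form a Markov chain that is still exactly stationary. Replacing a drift by its conditional expectation to preserve marginals is a classical device \cite{Gyo86,AF09}. What we need is a conformally invariant choice of visible region for which it can be used here.

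\section{Preliminaries}\label{sec::prelim}

\subsection{Conventions and Green's functions}

We work at a scale $R=2^n$. Given a small $\eps>0$, we put
\[ L=R^{\eps^{1/2}},\qquad M=R^{\eps^{1/5}},\qquad \Omega=B(0,RL),\qquad \Theta=R^{a/4+5\eps}.\]
Constants $C$ that appear in exponents, or that multiply $n$ times a power of $\eps$, depend only on $\gamma$. Other constants may depend on $\eps$. We take $\eps$ small and then $n$ large, so that $R^{C\eps}\le L$, $L^C\le M$ and $M^C\le R$ for every such $C$ that occurs. {\bf With high probability} means with probability $1-O(n^{-2})$.

Let $D\ni\infty$ be the connected complement of a continuum $K$. Let $G$ be its Green's function and put $\delta(z)=\dist(z,K)$. We use the following standard consequences of the Beurling, Harnack and Koebe estimates (see \cite[Chapter~3]{Law05}). First,
\begin{equation}\label{eqn::beurling}
G(z)\le C\big(\delta(z)/\diam K\big)^{1/2}.
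\end{equation}
Second, if $D'\subseteq D$ is another such domain and $z\in D'$, then
\begin{equation}\label{eqn::beurling2}
G'(z)\le C\big(\delta'(z)/\delta(z)\big)^{1/2}G(z).
\end{equation}
Indeed, $G'\le G\le 3G(z)$ on $B(z,\delta(z)/2)$, and one applies the Beurling estimate in this ball. Third, on $\{0<G\le5\}$ the hyperbolic metric of $D$ is comparable to $|dz|/\delta(z)$, and $\log G$ and $\log\delta$ have bounded hyperbolic gradients. All three statements hold with universal constants.

We also use the moment bounds for Gaussian multiplicative chaos \cite[Section~2]{RV14}. The LQG area of a ball has all negative moments, and positive moments of order less than $4/\gamma^2$. The mass of a boundary arc under $e^{-\xi h}$ has all negative moments, and positive moments of order less than $\kappa$. By Kahane's convexity inequality these bounds are uniform over fields whose covariances differ by a bounded amount.

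\subsection{The tiling}

We give each cell an independent exponential clock $E_S$ of mean one. The cell $S$ is added when the time integral of its rate reaches $E_S$.

Let $\|\cdot\|$ be the sup norm, and let $J=J(\eps)$ be a large integer. For dyadic $\rho$ and $x\in\rho\Z^2$, the {\bf frames} around $(x,\rho)$ are
\[ F_j=\{z:16^j\rho\le\|z-x\|\le4\cdot16^j\rho\},\qquad 1\le j\le 2J .\]
A frame is {\bf light} if $\mu(F_j)\le M$. Let $\ell$ be the dyadic number in $(\rho/2M,\rho/M]$. A light frame contains at most $M$ dyadic squares of side $\ell$ and mass at least one. So we can fix a box
\[ \Lambda_j=\{z:\|z-x\|\le s_j\},\qquad s_j\in\ell\Z\cap[2\cdot16^j\rho,\,3\cdot16^j\rho],\]
such that every dyadic square of side $\ell$ in $\Lambda_j$ that touches $\partial\Lambda_j$ has mass less than one. We call these the {\bf rim squares}. Each of them lies in a cell, which we call a {\bf rim cell}. A light frame has at most $M^2$ rim cells, and they cover $\partial\Lambda_j$.

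Finding good annuli around every point is a standard method for the LQG metric \cite{GM21}. Part (c) of the next lemma is the form of it that we need.

\begin{lemma}\label{lem::tiling}
There are $c_0,C_0>0$ depending only on $\gamma$ such that, with $A=(2C_0+10)/b$ and $J$ large enough, the following hold with high probability.
\begin{enumerate}[(a)]
\item If $R/n\le r\le4RL$ and $|z|\le nr$, then $R^{-\eps}r^a\le\mu(B(z,r))\le R^\eps r^a$.
\item Every ball of radius $R^{1-c_0}$ centered in $4\Omega$ has mass at least $R$. At most $R^{C_0}$ cells meet $2\Omega$, and their sides lie in $[R^{-C_0},2R^{1-c_0}]$.
\item Suppose that $z\in2\Omega$, $R^{-3A}\le r\le R$ and $\mu(B(z,r))\le L$. If $\rho\in[r/L,Lr]$ is dyadic, $x\in\rho\Z^2$ and $|x-z|\le Lr$, then at least $J$ of the frames around $(x,\rho)$ are light.
\item Every cell meeting $2\Omega$ has $E_S\le n^2$. Suppose that $\rho\in[R^{-C_0},R]$ is dyadic, $x\in\rho\Z^2\cap2\Omega$, and all cells meeting the frames around $(x,\rho)$ have side at most $\rho$. Then fewer than $J/2$ of the light frames have a rim cell with $E_S<M^{-3}$.
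\end{enumerate}
\end{lemma}

\begin{proof}
Let $h_r(z)$ be the circle average and put $s(z,r)=r^ae^{\gamma h_r(z)}$. The measure $\mu(z+r\,\cdot)/s(z,r)$ has the law of $\mu$. Call $B(z,r)$ a grid ball if $r$ is dyadic and $z\in r\Z^2$. Every ball contains, and is contained in, a grid ball of comparable radius.

Fix $p\in(1,4/\gamma^2)$. A dyadic square $S\subseteq B(0,R^2)$ of side $r\le1$ satisfies $\E\mu(S)^p\le R^Cr^{pa-p^2\gamma^2/2}$, and this exponent exceeds $2$. A union bound gives the lower bound on the sides in (b), and hence the bound on the number of cells. This fixes $C_0$ and $A$.

By the negative moment bounds, with high probability
\begin{equation}\label{eqn::lowertail}
\mu(B(z,r))\ge R^{-\eps/2}s(z,r)
\end{equation}
for all grid balls with $|z|\le R^3$ and $R^{-4A}\le r\le R^3$.

Part (a) involves $O(n^3)$ grid balls. Their circle averages have variance $O(n)$, so with high probability they are all at most $n^{2/3}$ in absolute value. Now (a) follows from \eqref{eqn::lowertail} and Markov's inequality.

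The first claim in (b) involves $O(R^{2c_0}L^2)$ grid balls. For each of them $h_r(z)-h_R(0)$ has variance $O((c_0+\sqrt\eps)n)$. With high probability all these differences are therefore $O((c_0+\sqrt\eps)n)$, with universal implicit constants. Since $a>2$, the claim follows from \eqref{eqn::lowertail} when $c_0$ and $\eps$ are small. It implies the upper bound on the sides.

For (c), choose a grid ball $B(z_1,r_1)\subseteq B(z,r)$ of comparable radius. By \eqref{eqn::lowertail}, $s(z_1,r_1)\le L^2$. The difference $h_\rho(x)-h_{r_1}(z_1)$ has variance at most $C\sqrt\eps\,n$, and there are at most $R^C$ such differences. With high probability they are all at most $C\eps^{1/4}n$, and then $s(x,\rho)\le R^{-\eps}M$.

Distinct frames are at positive distance from each other. So for any $J$ of them, the expectation of the product of the variables $\mu(F_j)/s(x,\rho)$ is finite, and by scaling it does not depend on $(x,\rho)$. The probability that $J$ frames have mass more than $R^\eps s(x,\rho)$ is thus $O(R^{-\eps J})$. For large $J$ we may take a union bound over $(x,\rho)$, which proves (c).

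For (d) we condition on $h$. The first claim is a union bound. In the second, different frames have disjoint sets of rim cells, and each set contains a clock smaller than $M^{-3}$ with probability at most $1/M$. The failure probability for a given $(x,\rho)$ is at most $4^JM^{-J/2}$, and we take a union bound again.
\end{proof}

From now on we write
\begin{equation}\label{eqn::y0}
y_0=R^{-A},\qquad \iota=R^{C_0+5}y_0^b,\qquad\text{so that}\quad R^{C_0}\iota\le1 .
\end{equation}
We will treat potentials below $y_0$ as zero, at the cost of a delay $\iota$ for each cell.

\subsection{The free boundary GFF and the radial zipper}

Let $\hF$ be the free boundary GFF on $\D$, with covariance $-\log|z-w|-\log|1-z\overline w|$. For $c\in\mathbf R$, let $m$ be the $\gamma$-LQG area measure of
\[ \mathfrak h=\hF-(Q+\xi)\log|\cdot|+c .\]
Since $Q+\xi>Q$, every neighborhood of $0$ has infinite $m$-mass.

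For $u\in\partial\D$ and $r\le1$, let $U(u,r)=\{ue^{-\zeta}:|\zeta|<r,\ \mathrm{Re}\,\zeta>0\}$. This set is contained in $B(u,r)$. Let $\hF_{u,r}$ be the average of $\hF(ue^{-\zeta})$ over the semicircle $|\zeta|=r$, $\mathrm{Re}\,\zeta>0$. Its variance is $2\log r^{-1}+O(1)$. Put
\[ \mathfrak s(u,r)=r^ae^{\gamma(\hF_{u,r}+c)},\qquad Z_r(u)=\exp\Big(-\xi(\hF_{u,r}+c)-\tfrac{\xi^2}{2}\var\hF_{u,r}\Big).\]
By \eqref{eqn::params},
\begin{equation}\label{eqn::Z}
Z_r(u)\asymp r^{1-b}\,\mathfrak s(u,r)^{-1/4}.
\end{equation}
Let $\nu=\lim_{r\to0}Z_r(u)\,du$ be the boundary chaos measure, where $du$ is the uniform probability measure on $\partial\D$. We write $|\nu|$ for its total mass.

We use three $\sigma$-finite measures.
\begin{enumerate}
\item Under $\MM$, the field $\hF$ has its usual law and $c$ is independent with ``law'' $e^{\xi c}dc$.
\item Under $\MM_u$, we add $2\xi\log|\cdot-u|$ to $\hF$ and give $c$ the ``law'' $dc$.
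\item $\MM^*$ is the measure $\nu(du)\,\MM(d\mathfrak h)$ on pairs $(\mathfrak h,u)$.
\end{enumerate}
By the Cameron--Martin theorem, $\MM^*=du\,\MM_u(d\mathfrak h)$.

The reverse radial coupling \cite[Theorem~5.1]{MS16} states the following. Let
\[ \mathfrak h_1=\hF+\tfrac{2}{\sqrt\kappa}\log|\cdot-1|-\tfrac{\kappa+6}{2\sqrt\kappa}\log|\cdot| ,\]
and let $f$ be an independent centered reverse radial $\SLE_\kappa$ map at a fixed time. Then $\mathfrak h_1\circ f+Q\log|f'|$ has the law of $\mathfrak h_1$ modulo additive constant. This is the only exact identity for $\SLE$ that we use.

\begin{lemma}\label{lem::zipper}
Sample $(\mathfrak h,u)$ from $\MM^*$ and run an independent radial $\SLE_\kappa$ from $u$ for capacity time $\theta$. Let $f$ be the inverse of its Loewner map. Then $f^*m=m(f(\cdot))$ has the same law as $m$.
\end{lemma}

\begin{proof}
We have $2/\sqrt\kappa=2\xi$ and $(\kappa+6)/(2\sqrt\kappa)=Q+\xi$. The centered reverse map has the law of the inverse forward map precomposed with the rotation taking $1$ to the final driving point \cite[Remark~4.1]{MS16}. An identity in law modulo constants becomes an identity in law once we add a constant sampled from $dc$. The final driving point is $u$ times a rotation that does not depend on $u$, so it is uniform and independent of the centered field. The lemma now follows from the change of coordinates rule \cite[Proposition~2.1]{DS11}.
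\end{proof}

\begin{lemma}\label{lem::tilt}
If $\Psi\ge0$ is a function of the restriction of $m$ to $\D\setminus\overline{U(u,r)}$, then $\MM_u[\Psi]=\MM[Z_r(u)\Psi]$.
\end{lemma}

\begin{proof}
The weight $Z_r(u)$ turns $e^{\xi c}dc$ into $dc$, and adds $-\xi\,\mathrm{cov}(\hF(z),\hF_{u,r})$ to $\hF(z)$. For $z\in\D\setminus\overline{U(u,r)}$, the function $k(\zeta)=-\log|z-ue^{-\zeta}|$ is harmonic on $\{|\zeta|\le r\}$. The covariance of $\hF(z)$ and $\hF(ue^{-\zeta})$ is $k(\zeta)+k(-\overline\zeta)+\mathrm{Re}\,\zeta$. Its semicircle average is $2k(0)$ plus a constant. So outside $\overline{U(u,r)}$ the shift is $2\xi\log|z-u|$ plus a constant, and the constant is absorbed by $dc$.
\end{proof}

The next lemma is a boundary version of Lemma~\ref{lem::tiling}(c). Let $J_1=J_1(\eps)$ be a large integer, and let $r_0$ be a dyadic number with $200^{J_1+1}r_0\le1$. Fix disjoint closed balls $B_1,\dots,B_{J_1}$ in $B(0,\frac1{100})\setminus\{0\}$. For $1\le j\le J_1$ put
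\[ q(m)=\min_j m(B_j),\qquad A_j(u,r)=\{w\in\D:\tfrac1{10}200^jr<|w-u|<10\cdot200^jr\}.\]

\begin{lemma}\label{lem::annuli}
Almost surely $m(\D\setminus B(0,\frac12))<\infty$. If $J_1$ is large, then for $u\in\partial\D$ and $r\le r_0$ the event
\begin{equation}\label{eqn::annuli}
\min_j m(A_j(u,r))\le (R/r)^\eps\,\mathfrak s(u,r)
\end{equation}
has probability at least $1-(r/R)^{100A}$. The same is true for $r=r_0$ with $q(m)$ on the left side. These events do not depend on $c$.
\end{lemma}

\begin{proof}
Let $p=\min(1,1/\gamma)$. Take a Whitney decomposition of $\D$ into squares $V$ whose diameter $|V|$ is about $\frac1{100}\dist(V,\partial\D)$. Let $\hF_V$ be the circle average at the center and scale of $V$. Put $Y_V=\hF_V-\hF_{u,r}$, and define $X_V$ by
\[ m(V)/\mathfrak s(u,r)=(|V|/r)^ae^{\gamma Y_V}X_V .\]
Choose for each $j$ a square $V_j$ that meets $A_j(u,r)$. The mutual distances of these squares are comparable to $r$, so
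\[ \var\sum_jY_{V_j}=\sum_j2\log(r/|V_j|)+O(1).\]
For $z\in V_j$, the increment $\hF(z)-\hF_{V_j}$ has bounded covariance with each $Y_{V_i}$, and with the corresponding increments in the other squares. Hence $\prod_jX_{V_j}$ has bounded expectation under the law weighted by $\prod_je^{p\gamma Y_{V_j}}$. Jensen's inequality under the weighted law gives
\[ \E\prod_j\big(m(V_j)/\mathfrak s(u,r)\big)^p\le C\prod_j(|V_j|/r)^{pa-p^2\gamma^2}.\]
The exponent is $Q-1$ if $\gamma\ge1$, and $2-\gamma^2/2$ if $\gamma<1$. In both cases it exceeds one. Each annulus meets $O(2^k)$ squares of diameter about $2^{-k}r$. Since $p\le1$, summing over the squares gives
\[ \E\prod_j\big(m(A_j(u,r))/\mathfrak s(u,r)\big)^p\le C .\]
So \eqref{eqn::annuli} fails with probability at most $C(r/R)^{\eps pJ_1}$. The same computation applies to the balls $B_j$. With a single factor it gives the first assertion.
\end{proof}

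\section{A truncated quantum Loewner evolution}\label{sec::qle}

In this section we construct the two growth processes to which DBM will be compared. They are indexed by a threshold $\lambda\in\{0,1\}$. The process with $\lambda=0$ is essentially the $\QLE$ approximation of \cite[Section~6.3]{MS16}, and the one with $\lambda=1$ is its truncation. We first list the properties that Section~\ref{sec::compare} will use.

Suppose that we have a measure $\tmu$ on $\{|z|>R\}$ and a decreasing family of simply connected domains $D_\tau\ni\infty$. Let $G_\tau$ be the Green's function of $D_\tau$, extended by zero, and put $\delta_\tau(z)=\dist(z,\C\setminus D_\tau)$. A point $z\in D_\tau$ is {\bf heavy} at time $\tau$ if
\[ G_\tau(z)\ge5\qquad\text{or}\qquad \tmu\big(B(z,\delta_\tau(z)/100)\big)>1 .\]
It is {\bf active} if a path of heavy points joins it to $\infty$. We also write
\[ \beta_\tau(z)=\tmu\big(B(z,\delta_\tau(z)/\sqrt n)\big).\]

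\begin{proposition}\label{prop::qle}
Fix $\lambda\in\{0,1\}$. With high probability there exist a measure $\tmu$ with
\begin{equation}\label{eqn::density}
R^{-4\eps}(R/|z|)^{a-\gamma\xi}\le\frac{d\tmu}{d\mu}(z)\le1\qquad\text{for }|z|\ge3R/2,
\end{equation}
domains $(D_\tau)_{0\le\tau\le3\Theta}$, and functions $v_\tau\ge0$ on $D_\tau$, with the following properties. The family $D_\tau$ is decreasing, right continuous and piecewise constant. Its complements contain $B(0,R)$ and lie in $B(0,R^{1+C\eps})$. We have $G_0\ge1/2$ on $\{|z|\ge2R\}$. Moreover:
\begin{enumerate}[(i)]
\item If $z\in\Omega$ and $G_{\tau'}(z)>y_0$ for all $\tau'\in[\sigma,\tau)$, then
\[ \Big|G_\sigma(z)^b-G_\tau(z)^b-\int_\sigma^\tau v_{\tau'}(z)\,d\tau'\Big|\le y_0^2 .\]
\end{enumerate}
In the remaining statements we assume that $y_0\le G_\tau(z)\le5$. If $\lambda=1$, we also assume that $z$ is active at time $\tau$.
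\begin{enumerate}[(i)]
\setcounter{enumi}{1}
\item $v_\tau(z)\ge R^{-3\eps}\beta_\tau(z)^{-1/4}$.
\item If $\lambda=1$, then $v_\tau(z)\le L$.
\item If $\lambda=1$ and $\beta_\tau(z)\le1$, then some point of $D_\tau$ within hyperbolic distance $C\eps n$ of $z$ is not active.
\end{enumerate}
\end{proposition}

\subsection{The visible region}

Write $\D_r=B(0,r)$. Let $m$ be a measure on $\D$ that gives infinite mass to every neighborhood of $0$. A {\bf chain} for $m$ is a finite sequence of univalent maps $\varphi_0,\dots,\varphi_k\colon\D\to\D$ such that
\[ 0\in\varphi_0(\D_{1/100}),\qquad \varphi_{i}\big(\overline{\D_{1/100}}\big)\subseteq\varphi_{i-1}(\D_{1/2})\ \ (i\ge1),\qquad m\big(\varphi_i(\D_{1/100})\big)>\lambda\ \ (i\ge0).\]
The {\bf visible region} $O=O(m)$ is the union of the sets $\varphi_k(\D_{1/2})$ over all chains. It is open and connected, and it contains $\D_{1/2}$. We put
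\[ X(m)=\one_{O(m)}\,m .\]
The conditions defining a chain are open under locally uniform convergence. So it suffices to use maps from a countable dense family, and $X$ is measurable. The measures $m$ and $X(m)$ have the same chains, so $X$ determines $O$. If $\lambda=0$ and $m$ has full support, then $O=\D$.

\begin{lemma}\label{lem::visible}
The visible region has the following properties.
\begin{enumerate}[(a)]
\item If $f\colon\D\to\D$ is univalent and $f(0)=0$, then $X(f^*m)=X(f^*X(m))$.
\item Let $U$ be open and disjoint from $O(m)$. If $m'$ agrees with $m$ off $\overline U$, then $O(m')=O(m)$ and $X(m')=X(m)$.
\item Let $\lambda=1$, $u\in\partial\D$ and $r\le r_0$. If $O$ meets $B(u,2r)$, then $m(A_j(u,r))>1$ for every $j$.
\item Let $\phi_w$ be a M\"obius automorphism of $\D$ with $\phi_w(0)=w$. If $m(\phi_{w'}(\D_{1/100}))>\lambda$ for every $w'$ on a path from $0$ to $w$, then $\phi_w(\D_{1/2})\subseteq O$.
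\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $(\varphi_i)$ is a chain for $f^*m$, then $(f\circ\varphi_i)$ is a chain for $m$. Thus $f(O(f^*m))\subseteq O(m)$, and $f^*m$ and $f^*X(m)$ have the same chains.

(b) By the Schwarz lemma, the first set whose mass is tested lies in $\D_{1/2}$. Each later one lies in $\varphi_{i-1}(\D_{1/2})$. The open set $O(m)$ is disjoint from $\overline U$. By induction on the length, $m$ and $m'$ have the same chains.

(c) Since $O$ is connected, some set $\varphi_k(\D_{1/2})$ from a chain contains a point at distance exactly $200^jr$ from $u$. For the metric $2|dw|/(1-|w|^2)$, this set has diameter at most $2\log3$, and $\log|w-u|$ is $1$-Lipschitz. So the set lies in $A_j(u,r)$, and it has mass more than one.

(d) The maps $\phi_{w'}$ at closely spaced points of the path form a chain.
\end{proof}

\subsection{The conditional driving measure}

Let $W$ be the event $\{1<q(m)\le R^4\}$. It is determined by $X$. Let $q_0$ and $\nu_0$ be the values of $q(m)$ and $\nu$ at $c=0$. The variable $q_0$ has a finite mean and all negative moments, and $|\nu_0|$ has a finite fourth moment. Given $\hF$, the event $W$ confines $c$ to an interval of length $O(n)$, on which
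\begin{equation}\label{eqn::window}
q_0^{-1/4}\le e^{\xi c}\le Rq_0^{-1/4}.
\end{equation}
In particular $\MM(W)$ and $\MM^*(W)$ are finite. On $W$ we define
\[ N=N(X)=\MM[\nu\mid X].\]
Then $N/|N|$ is the conditional law of $u$ given $X$ under $\MM^*$.

Put $d(u)=\dist(u,O)$. We call $X\in W$ {\bf good} if the following hold.
\begin{enumerate}
\item[(G1)] If $|w|\ge e^{-5}$, $y=1-|w|\ge y_0/2$ and $B(w,y/n)\subseteq O$, then
\[ \int\frac{N(du)}{|u-w|^2}\ge R^{-2\eps}y^{-b}\,m(B(w,y/n))^{-1/4}.\]
\item[(G2)] If $\lambda=1$, then $N\le R^\eps d(u)^{1-b-\eps}du+N'$ for a measure $N'$ with $|N'|\le y_0^3$.
\end{enumerate}
The upper bound (G2) is the purpose of the truncation.

\begin{lemma}\label{lem::good}
We have
\[ \MM^*\big(W,\ X\text{ is not good}\big)\le y_0^{10},\qquad \MM^*\big(W,\ |N|>R^\eps q(m)^{-1/4}\big)\le CnR^{-\eps}.\]
\end{lemma}

\begin{proof}
We start with (G1). Choose a family of at most $R^C$ balls $B'$ such that each ball $B(w,y/n)$ in (G1) contains one of comparable radius. Let $y'$ be the distance from the center of $B'$ to $\partial\D$, and let $u'$ be the nearest boundary point. Let $I'$ be the arc of length $y'$ centered at $u'$. For each $p$, the $p$-th negative moments of
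\[ \frac{\nu(I')}{y'Z_{y'}(u')}\qquad\text{and}\qquad\frac{m(B')}{\mathfrak s(u',y')}\]
are bounded by a power of $n$. Let $\mathcal F$ be the event that
\[ \nu(I')<R^{-\eps}(y')^{2-b}m(B')^{-1/4}\quad\text{for some }B' .\]
This event does not depend on $c$. By \eqref{eqn::Z}, its probability is smaller than any power of $R^{-1}$. By \eqref{eqn::window} and the Cauchy--Schwarz inequality, the same is true of $\MM(W\cap\mathcal F)$. Hence it is true of the $\MM$-measure of
\[ W'=W\cap\{\MM(\mathcal F\mid X)>1/2\}.\]
Also $\MM[|\nu|^2;W]\le C\,\E[q_0^{1/4}|\nu_0|^2]<\infty$, so $\MM^*(W')\le C\,\MM(W')^{1/2}$.

If $B'\subseteq O$, then $m(B')$ is determined by $X$. On $W\setminus W'$ we thus have $N(I')\ge\frac12R^{-\eps}(y')^{2-b}m(B')^{-1/4}$ for all such $B'$. This implies (G1).

We turn to (G2), so let $\lambda=1$. Some neighborhood of $\partial\D$ has mass less than one, and the sets $\varphi(\D_{1/2})$ have bounded hyperbolic diameter. Hence $O$ is relatively compact in $\D$, and $d(u)>0$. Let $r(u)$ be the largest dyadic number that is at most $\min(d(u),r_0)$.

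By Lemma~\ref{lem::visible}(b), the event $\{r(u)=r\}$ and the value of $X$ on it depend only on the restriction of $m$ to $\D\setminus\overline{U(u,r)}$. For $\Psi(X,u)\ge0$ vanishing off $W$, Lemma~\ref{lem::tilt} therefore gives
\[ \MM^*[\Psi]=\int\sum_r\MM_u[\Psi;\,r(u)=r]\,du=\int\MM\big[Z_{r(u)}(u)\,\Psi\big]\,du .\]
That is, $N$ has the density $\MM[Z_{r(u)}(u)\mid X]$.

For $r<r_0$, let $\mathcal E(u,r)$ be the event \eqref{eqn::annuli}. For $r=r_0$, let it be the version with $q(m)$. When $r=r(u)$, the left side of the relevant inequality exceeds one. This follows from Lemma~\ref{lem::visible}(c) if $r(u)<r_0$, and from the definition of $W$ if $r(u)=r_0$. On $\mathcal E(u,r(u))$ we thus have $\mathfrak s(u,r(u))\ge(r(u)/R)^\eps$, and \eqref{eqn::Z} gives
\[ Z_{r(u)}(u)\le R^\eps d(u)^{1-b-\eps}.\]
Let $N'$ be the contribution to $N$ from the complement of $\mathcal E(u,r(u))$. At $c=0$ we have $\E Z_r(u)^2\le Cr^{-2\xi^2}$. So Lemma~\ref{lem::annuli} and the Cauchy--Schwarz inequality give
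\[ \MM^*\Big[\frac{|N'|}{|N|};W\Big]=\MM\big[|N'|;W\big]\le Cn\sum_{r\le r_0}r^{-\xi^2}(r/R)^{50A}\le y_0^{40}.\]
Off a set of $\MM^*$-measure at most $y_0^{20}$, we get $|N'|\le y_0^{20}|N|\le y_0^{20}(R^\eps+|N'|)$. This proves (G2).

Finally, by Jensen's inequality and because $\gamma/4=\xi$,
\[ \MM^*\big[|N|\,q(m)^{1/4};W\big]\le\MM\big[|\nu|^2q(m)^{1/4};W\big]\le Cn\,\E\big[|\nu_0|^2q_0^{1/4}\big].\]
Markov's inequality gives the second bound in the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop::qle}}

{\bf Step 1: the coupling.} The field $h(R/\zeta)-h_R(0)$ is again a whole-plane GFF. On $\D$, both it and $\hF$ are sums of a zero boundary GFF and an independent harmonic function. We couple them so that their zero boundary parts agree. We add $2\xi\log|\cdot-u|$ to $\hF$ for an independent uniform $u$. We choose $c$ uniformly in $[(Q-2\eps)\log R,(Q-\eps)\log R]$.

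Let $m_0$ be the resulting area measure. Since the interval has length at least one, the law of $m_0$ is dominated by the law of $m$ under $\MM^*$. Let $\tmu$ be the image of $m_0$ under $\zeta\mapsto z=R/\zeta$. By the change of coordinates rule,
\[ \gamma^{-1}\log\frac{d\tmu}{d\mu}=(Q-\xi)\log|\zeta|+c-Q\log R-h_R(0)+\mathfrak g(\zeta),\]
where $\mathfrak g$ is harmonic and its law does not depend on $R$. With high probability $|h_R(0)|+\sup_{\D_{2/3}}|\mathfrak g|\le n^{2/3}$. This gives \eqref{eqn::density}.

\medskip\noindent
{\bf Step 2: the Markov chain.} Fix a small $\theta>0$, which will depend on $R$. Put $t_*=10\kappa\eps\log R$, and let $f_0$ be the identity. Given $f_k$, put $X_k=X(f_k^*m_0)$. We stop if $X_k\notin W$ or $k\theta\ge t_*$. Otherwise we sample $u_k$ from $N_k/|N_k|$, where $N_k=N(X_k)$, and run an independent radial $\SLE_\kappa$ from $u_k$ for time $\theta$. We let $f_{k+1}$ be the composition of $f_k$ with the inverse of the Loewner map of this $\SLE$.

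By Lemma~\ref{lem::visible}(a), $X_{k+1}$ is a function of $X_k$ and the new $\SLE$. So $(X_k)$ is a Markov chain. Recall that $N/|N|$ is the conditional law of $u$ given $X$. By Lemma~\ref{lem::zipper} and induction, the law of $X_k$ on the event that we have not yet stopped is dominated by the law of $X$ under $\MM^*$.

Let $\Phi_k=R/f_k$, so that $f_k^*m_0=\Phi_k^*\tmu$. Put $t=k\theta$. By Koebe's theorems, the complement of $\Phi_k(\D)$ lies in $B(0,4Re^t)$. Moreover each $\Phi_k(B_j)$ lies in $\{2R\le|z|\le CRe^t\}$ and contains a ball of radius $Re^t/C$. Lemma~\ref{lem::tiling}(a) and \eqref{eqn::density} then give
\begin{equation}\label{eqn::q}
R^{a-6\eps}e^{\gamma\xi t}\le q(f_k^*m_0)\le R^4 .
\end{equation}
So with high probability the chain runs until capacity time $t_*$.

By Lemma~\ref{lem::good} and Markov's inequality, two further statements hold with high probability. The steps at which $X_k$ is not good have total capacity at most $y_0^5$. The steps at which $|N_k|>R^\eps q(f_k^*m_0)^{-1/4}$ have total capacity at most $1/4$.

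\medskip\noindent
{\bf Step 3: the time change.} Give a good step the duration $\theta/|N_k|$, and every other step the duration zero. By \eqref{eqn::q}, the steps in the last unit of capacity time have total duration at least
\[ \tfrac12R^{-\eps}\big(R^{a-6\eps}e^{\gamma\xi(t_*-1)}\big)^{1/4}>3\Theta .\]
Each $\tau\in[0,3\Theta]$ therefore falls in the half-open time interval of a good step $k$. We put $D_\tau=\Phi_k(\D)$. For $z=\Phi_k(w)$ we have $G_\tau(z)=-\log|w|$, and we define
\[ v_\tau(z)=b\,G_\tau(z)^{b-1}\int\frac{1-|w|^2}{|u-w|^2}\,N_k(du).\]

To prove (i), let $U_t$ be the driving function of the concatenated $\SLE$s, in capacity time. Let $w_t$ be the image of $R/z$ under the Loewner flow. The Loewner equation gives
\[ \frac{d}{dt}(-\log|w_t|)^b=-\psi_z(t,U_t),\qquad \psi_z(t,u)=b\,(-\log|w_t|)^{b-1}\frac{1-|w_t|^2}{|u-w_t|^2}.\]
Freeze $\psi_z$ when $-\log|w_t|$ reaches $y_0/2$. For $z\in\Omega$ the functions $\psi_z$ are then bounded by $Cy_0^{-2}$, and they are Lipschitz with a constant depending only on $R$ and $\eps$. So they lie in a deterministic compact set of continuous functions.

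For a fixed $\psi$ in this set, the sums
\[ \sum_{j<k}\theta\Big(\psi(j\theta,u_j)-\int\psi(j\theta,u)\frac{N_j(du)}{|N_j|}\Big)\]
form a martingale with variance $O(\theta)$ as $\theta\to0$. Also $\E|U_t-u_j|=O(\sqrt\theta)$ during step $j$. We apply Doob's inequality on a finite net of the compact set. If $\theta$ is small enough, then with high probability the following holds for all $z$ and all time intervals: replacing $\psi_z(t,U_t)$ by the average of $\psi_z(j\theta,\cdot)$ against $N_j/|N_j|$ changes its integral by at most $y_0^2/2$.

For a good step, $\theta$ times this average is the duration of the step times $v_\tau(z)$. The steps that are not good, together with the two end steps, contribute at most $Cy_0^{-2}(y_0^5+2\theta)$. This is much smaller than $y_0^2$. In particular the freezing level is not reached by time $\tau$ in (i), and (i) follows. The steps that precede the first good one have capacity at most $y_0^5$, which gives the bound on $G_0$.

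\medskip\noindent
{\bf Step 4: the speed bounds.} Let $z=\Phi_k(w)$ satisfy $y_0\le G_\tau(z)\le5$, and put $y=1-|w|$. Then $y\asymp G_\tau(z)$ and
\[ v_\tau(z)\asymp y^b\int|u-w|^{-2}N_k(du).\]
If $z'=\Phi_k(w')$ is heavy, then $\phi_{w'}(\D_{1/100})$ has $f_k^*m_0$-mass more than one. Indeed, this set contains $0$ when $G_\tau(z')\ge5$. In any case its image contains $B(z',\delta_\tau(z')/100)$, by the Schwarz lemma. By Lemma~\ref{lem::visible}(d), an active point $z$ therefore has $B(w,y/n)\subseteq O$. For $\lambda=0$ this holds for every $z$. By Koebe's theorem, $\Phi_k(B(w,y/n))\subseteq B(z,\delta_\tau(z)/\sqrt n)$. So (ii) follows from (G1).

Now let $\lambda=1$. Since $w\in O$, we have $d(u)\le|u-w|$. Then (G2) gives
\[ \int\frac{N_k(du)}{|u-w|^2}\le R^\eps\int|u-w|^{-1-b-\eps}du+y_0^3y^{-2}\le R^{C\eps}y^{-b},\]
where we used $y\ge y_0/2$. This proves (iii).

For $Y\ge1$, the same computation bounds the contribution to this integral from those $u$ with $|u-w|>Yy$ or $d(u)<y/Y$. The bound is
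\[ R^{C\eps}\big(Y^{-b}+Y^{-1/3}\big)y^{-b}+4y_0 .\]
If $\beta_\tau(z)\le1$, then the whole integral is at least $R^{-2\eps}y^{-b}$ by (G1). Taking $Y=R^{C'\eps}$ with $C'$ large, we find a point $u$ with $|u-w|\le Yy$ and $d(u)\ge y/Y$. The point $(1-y/2Y)u$ is not in $O$, so its image is not active. Its hyperbolic distance from $w$ is $O(\log Y)$. This proves (iv). \qed

\section{Comparison with DBM}\label{sec::compare}

We now prove the following statement about a single scale. We allow any rates $r_t(S)$ for the cells adjacent to the cluster, and we write $\omega_t=\omega_{K_t}$. Let $\mathcal S_R$ be the set of cells that meet $\Omega$ and lie in $\{|z|\ge2R\}$.

\begin{proposition}\label{prop::scale}
With high probability, the field and the clocks are such that the following hold for every choice of rates.
\begin{enumerate}[(i)]
\item If $r_t(S)\le R^\eps\omega_t(S)^{-b}$ for $S\in\mathcal S_R$, then $K_t\subseteq\Omega$ for $t\le M^{-C}R^{a/4}$.
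\item If $r_t(S)\ge R^{-\eps}\omega_t(S)^{-b}$ for $S\in\mathcal S_R$, and $K_s\supseteq B(0,2R)$, then $K_t\supseteq B(0,4R)$ for $t\ge s+M^5R^{a/4}$.
\end{enumerate}
\end{proposition}

We work on the event that the conclusions of Lemma~\ref{lem::tiling} and Proposition~\ref{prop::qle} hold. The arguments are then deterministic.

Both parts use one observation. If $|z|=4R$, then $G_0(z)\le\log4$, and $\beta_\tau(z)\le R^{a+2\eps}$ for all $\tau$. So $v_\tau(z)\ge R^{-a/4-4\eps}$ whenever Proposition~\ref{prop::qle}(ii) applies. By Proposition~\ref{prop::qle}(i),
\begin{equation}\label{eqn::circle}
G_\Theta(z)\le y_0\quad\text{if $|z|=4R$ and either $\lambda=0$ or $z$ is active throughout $[0,\Theta]$.}
\end{equation}

\subsection{DBM is not too fast}

Here we prove Proposition~\ref{prop::scale}(i), using the process with $\lambda=0$. Let $H_\tau=\{G_\tau\le y_0\}$. These sets increase with $\tau$ and lie in $\frac12\Omega$. By the maximum principle, $H_\tau$ contains every bounded complementary component of any of its compact subsets. In particular $H_\Theta\supseteq\overline{B(0,4R)}$, by \eqref{eqn::circle}. The maximum principle also gives, for a cluster $K$,
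\begin{equation}\label{eqn::maxprinciple}
G_\tau\le G_K+y_0\qquad\text{whenever }K\subseteq H_\tau .
\end{equation}

\begin{lemma}\label{lem::eat}
Suppose that $z\in\Omega$, $|z|\ge3R$, $\rho\le R/n$ and $\mu(B(z,\rho))\le M$. Suppose also that $H_\sigma$ meets $B(z,n^{1/4}\rho)$. Then $z\in H_\tau$ whenever $\sigma+MG_\sigma(z)^b+\iota/2\le\tau\le3\Theta$.
\end{lemma}

\begin{proof}
Let $\tau\ge\sigma$. If $\delta_\tau(z)\ge2n^{1/4}\rho$, then Harnack's inequality gives $G_\tau(z)\le3y_0$. So as long as $G_\tau(z)>3y_0$, we have $\delta_\tau(z)<2n^{1/4}\rho$. This implies that $G_\tau(z)\le1$, by \eqref{eqn::beurling}, and that $\beta_\tau(z)\le M$. Hence $v_\tau(z)\ge1/M$.

While $y_0<G_\tau(z)\le3y_0$, we use the crude bound $\beta_\tau(z)\le R^4$. It gives $v_\tau(z)\ge R^{-2}$. The lemma follows from Proposition~\ref{prop::qle}(i) and \eqref{eqn::y0}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop::scale}(i)]
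Let $t_0=0$, and let $t_1,t_2,\dots$ be the successive times at which cells are added. For a constant $C_1$ chosen below, put
\[ \tau_i=\Theta+M^{C_1}t_i+i\iota .\]
We show by induction that $K_{t_i}\subseteq H_{\tau_i}$ as long as $M^{C_1}t_i\le\Theta$. This implies (i). It holds for $i=0$ because $K_0\subseteq B(0,4R)$.

Assume the statement for all indices less than $i$. The first $i$ added cells meet $\frac12\Omega$, so $i\le R^{C_0}$ and $\tau_i\le3\Theta$. Let $S$ be the cell added at time $t_i$. It is enough to show that each $z\in S$ with $|z|>4R$ lies in $H_{\tau_i}$. The clock of $S$ may be very small, so we look for a barrier around $z$ at which DBM had to wait.

\medskip\noindent
{\bf Step 1: two boxes around $z$.} Put $J'=16^{2J+1}$. Let $\rho$ be the largest dyadic number at most $R/n$ such that the box $\{\|\cdot-z\|\le J'\rho\}$ meets a cell of side at least $\rho$. Then $\rho$ is at least the side of $S$, and $\rho\le2R^{1-c_0}$ by Lemma~\ref{lem::tiling}(b). By maximality, every cell meeting $\{\|\cdot-z\|\le2J'\rho\}$ has side at most $\rho$. A cell of side $\rho$ contains a ball of radius $\rho/2$ and mass less than one.

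Let $x$ be a point of $\rho\Z^2$ nearest to $z$. By Lemma~\ref{lem::tiling}(c) and (d), there are two light frames around $(x,\rho)$ such that all rim cells of the outer one have $E_S\ge M^{-3}$. Let $\Lambda'$ and $\Lambda$ be the boxes of the inner and outer frame. The cell $S$ lies in the interior of $\Lambda'$, and $\Lambda'$ is at most one eighth the size of $\Lambda$. The box $\Lambda$ is disjoint from $K_0$.

\medskip\noindent
{\bf Step 2: the wait at the outer box.} The interior of $\Lambda$ is not filled in before a cell meeting it is added, since otherwise $S$ would never be added. Let $S_1$ be the first added cell that meets the interior of $\Lambda$, and let $t'\le t_i$ be the time at which it is added. It touches a cluster that is disjoint from the interior of $\Lambda$. So $S_1$ overlaps a rim square, and hence contains that square. In particular $S_1$ is a rim cell, and $E_{S_1}\ge M^{-3}$.

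For $t<t'$, the function $G_{K_t}$ is positive and harmonic inside $\Lambda$. The center of a rim square is at distance at least $\rho/4M$ from $\partial\Lambda$. Harnack's inequality gives
\begin{equation}\label{eqn::harnack}
\max_{\partial\Lambda'}G_{K_t}\le M^{C_2}\,\omega_t(S_1),\qquad t<t',
\end{equation}
for a universal $C_2$.

We claim that there is a time $t<t'$ at which $K_t$ meets $S_1$ and
\begin{equation}\label{eqn::wait}
\omega_t(S_1)^b\le M^4(t'-t+y_0).
\end{equation}
If not, integrating the rate of $S_1$ would give
\[ E_{S_1}\le R^\eps M^{-4}\log(1+\Theta/y_0)<M^{-3}.\]

\medskip\noindent
{\bf Step 3: surrounding the inner box.} Take $t$ as in \eqref{eqn::wait}, and put $\sigma=\Theta+M^{C_1}t+(i-1)\iota$. By the induction hypothesis $K_t\subseteq H_\sigma$, so $H_\sigma$ meets $S_1$. For $z'\in\partial\Lambda'$, the ball $B(z',\rho)$ lies in a light frame, and $S_1\subseteq B(z',n^{1/4}\rho)$. So Lemma~\ref{lem::eat} applies to $z'$.

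Choose $C_1=C_2+5$. By \eqref{eqn::maxprinciple}, \eqref{eqn::harnack} and \eqref{eqn::wait},
\[ MG_\sigma(z')^b\le M^{C_1}(t'-t+y_0)+My_0^b\le M^{C_1}(t_i-t)+\iota/2 .\]
Hence $\partial\Lambda'\subseteq H_{\tau_i}$, and therefore $z\in H_{\tau_i}$.
\end{proof}

\subsection{DBM is not too slow}

\begin{proof}[Proof of Proposition~\ref{prop::scale}(ii)]
We use the process with $\lambda=1$. Shift time so that $s=0$. We may assume that the cluster stays bounded over the times considered, since otherwise it equals $\C$.

Call a point {\bf spent} at time $\tau$ if $G_\tau(z)\le y_0$ or if it is not heavy. A spent point remains spent. It has $G_\tau<5$, so it lies in $B(0,R^{1+C\eps})$. For a cell $S\not\subseteq K_0$, let $\tau(S)$ be the first time at which some point of $S$ is spent. List the cells with $\tau(S)\le\Theta$ as $S_1,S_2,\dots$ in order of $\tau(S)$. There are at most $R^{C_0}$ of them. We show by induction that
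\begin{equation}\label{eqn::induction}
S_i\subseteq K_{t_i},\qquad t_i=M^4\tau(S_i)+i\iota .
\end{equation}

This will suffice. Indeed, \eqref{eqn::induction} implies that no point outside $K_{M^4\Theta+1}$ is spent by time $\Theta$. The complement of this cluster is connected, so its points are active throughout $[0,\Theta]$. By \eqref{eqn::circle}, the cluster then contains the circle $|z|=4R$, and hence the disk that it bounds.

Assume \eqref{eqn::induction} for indices less than $i$, and suppose that it fails for $i$. Put $\tau_*=\tau(S_i)$. For $\tau<\tau_*$, write $K^\tau$ for the cluster at time $M^4\tau+(i-1)\iota$.

\medskip\noindent
{\bf Step 1: consequences of the induction hypothesis.} A cell $S\not\subseteq K^\tau$ has no point that is spent at time $\tau$. Since the complement of $K^\tau$ is connected, every point of such a cell is active at time $\tau$. In particular this complement lies in $D_\tau$, so $G_{K^\tau}\le G_\tau$.

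Suppose that $S$ also meets $\Omega$, and let $p$ be its center. Then $\delta_\tau(p)$ is at least $50$ times the side of $S$. If $G_\tau(p)\ge5$, this follows from \eqref{eqn::beurling} and Lemma~\ref{lem::tiling}(b). Otherwise it holds because $p$ is heavy and $\tmu(S)<1$. By Harnack's inequality, $\max_SG_\tau\le2\min_SG_\tau$.

Potentials decrease with time, and $E_S\le n^2$. So once a cluster containing $K^\tau$ meets $S$, it absorbs $S$ within a further time
\begin{equation}\label{eqn::absorb}
R^{2\eps}\big(\min\nolimits_SG_\tau\big)^b .
\end{equation}

\medskip\noindent
{\bf Step 2: going back in time.} Let $z\in S_i$ be spent at time $\tau_*$. Put $g=G_{\tau_*}(z)$ and $r=\delta_{\tau_*}(z)/100$. Either $g\le y_0$, or else $\tmu(B(z,r))\le1$. In the second case \eqref{eqn::density} gives $\mu(B(z,r))\le L$. Then $r\le R^{1-c_0}$ by Lemma~\ref{lem::tiling}(b), and $g\le R^{-c_0/3}$ by \eqref{eqn::beurling}. In both cases $g$ is small.

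We have $G_0(z)\ge1/2$, and $G_\tau(z)>y_0$ for $\tau<\tau_*$. By Proposition~\ref{prop::qle}(i), the jumps of $G_\tau(z)^b$ up to time $\tau_*$ are at most $y_0^2$. So $g\ge y_0/2$, and there is a time $\sigma<\tau_*$ with
\[ 2g\le G_\sigma(z)\le3g .\]
Since $S_i\not\subseteq K_{t_i}$, Step 1 shows that $z$ is active at all times before $\tau_*$.

\medskip\noindent
{\bf Step 3: the case $g\le y_0$.} Follow the gradient line of $G_\sigma$ down from $z$. It reaches the level $y_0$, so it meets $K^\sigma$. It passes through at most $R^{C_0}$ cells, and each has $\min G_\sigma\le3y_0$. By \eqref{eqn::absorb}, DBM started from $K^\sigma$ absorbs all of them within time $\iota$. One of them is $S_i$, which is a contradiction.

\medskip\noindent
{\bf Step 4: the case $g>y_0$.} By Proposition~\ref{prop::qle}(i) and (iii),
\[ L(\tau_*-\sigma)\ge(2^b-1)g^b-y_0^2 .\]
Hence $M^4(\tau_*-\sigma)\ge M^3g^b$. We will have a contradiction if DBM started from $K^\sigma$ absorbs $S_i$ within time $M^3g^b$.

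By \eqref{eqn::beurling2}, $\delta_\sigma(z)\asymp r$. So $\beta_\sigma(z)\le\tmu(B(z,r))\le1$. Proposition~\ref{prop::qle}(iv) gives a point $z'$ that is not active at time $\sigma$ and is within hyperbolic distance $C\eps n$ of $z$ in $D_\sigma$. By Step 1, $z'\in K^\sigma$.

Consider the hyperbolic geodesic from $z'$ to $z$. Along it we have $G_\sigma\le R^{C\eps}g\le1$. The distance $\delta_\sigma$ is within a factor $R^{C\eps}$ of $r$, and the distance to $z$ is at most $R^{C\eps}r$. Choose points $z'=z_0,z_1,\dots,z_l=z$ on the geodesic, with $l\le Cn^2$ and $|z_{k+1}-z_k|\le\rho_k$. Here $\rho_k$ is the largest dyadic number that is at most $\delta_\sigma(z_k)/n$.

Apply Lemma~\ref{lem::tiling}(c) to the ball $B(z,r)$, with $\rho=\rho_k$ and with $x$ a point of $\rho_k\Z^2$ nearest to $z_k$. We obtain a box $\Lambda^k\subseteq B(z_k,\delta_\sigma(z_k)/2)$ that has $z_k$ and $z_{k+1}$ in its interior. Its boundary is covered by at most $M^2$ rim cells, and each of these has $\min G_\sigma\le R^{C\eps}g$.

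Suppose that the cluster contains $z_k$. It is connected and contains the origin, so it meets $\partial\Lambda^k$. By \eqref{eqn::absorb}, it absorbs all the rim cells within time $M^2R^{C\eps}g^b$. It then contains $\Lambda^k$, and hence $z_{k+1}$. After $l$ such rounds it contains $z$, and one more use of \eqref{eqn::absorb} absorbs $S_i$. The total time is less than $M^3g^b$, as required.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm::main} and Corollary~\ref{cor::off}}

\begin{proof}[Proof of Theorem~\ref{thm::main}]
Fix a small $\eps$. For all large $n$, the rates satisfy both hypotheses of Proposition~\ref{prop::scale}. By the Borel--Cantelli lemma, its conclusions almost surely hold for all large $n$.

Part (i) shows that $K_t$ is bounded for every $t$, and that $T(z)\ge M^{-C}R^{a/4}$ when $|z|\ge RL$. Every fixed ball is absorbed in finite time, because each cell has a rate that is bounded below once it touches the cluster. Summing (ii) over dyadic scales gives $T(z)\le M^6R^{a/4}$ for $|z|\le R$ and large $n$. Letting $\eps\to0$ along a sequence, we get $T(z)=|z|^{a/4+o(1)}$.

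It remains to count cells. At least $\mu(B(0,R))$ cells meet $B(0,R)$. By Lemma~\ref{lem::tiling}(b), these cells have $O(n)$ different sizes. The dyadic parent of each has mass at least one and lies in $B(0,2R)$. So their number is at most $Cn\,\mu(B(0,2R))$. By Lemma~\ref{lem::tiling}(a), both bounds are $R^{a+o(1)}$. The cluster $K_t$ lies between two balls of radius $t^{4/a+o(1)}$, so $\#K_t=t^{4+o(1)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor::off}]
A cluster that meets a cell $S\in\mathcal S_R$ has diameter at least $R$. By \eqref{eqn::beurling} and Lemma~\ref{lem::tiling}(b), $\omega_t(S)\le R^{-c_0/3}$. Put $c'=c_0|\eta-\eta_\gamma|/3$.

If $\eta>\eta_\gamma$, then the process $K_{R^{c'}t}$ satisfies the hypothesis of Proposition~\ref{prop::scale}(i). This gives $T(z)\ge|z|^{a/4+c'-o(1)}$. If $\eta<\eta_\gamma$, then $K_{R^{-c'}t}$ satisfies the hypothesis of (ii). This gives $T(z)\le|z|^{\max(a/4-c',0)+o(1)}$. We count cells as before.
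\end{proof}

\section{Fluctuations}\label{sec::fluct}

In this section we prove Theorem~\ref{thm::fluct}. The argument is Aldous's concentration lemma for monotone Markov chains \cite{Ald16}, in exponential form. Theorem~\ref{thm::main} supplies the absence of explosion and the size of $T(z)$.

\begin{proof}[Proof of Theorem~\ref{thm::fluct}]
We condition on $h$, and consider only clusters that can be reached from $K_0$. The process does not explode from any of them. By Lemma~\ref{lem::tiling}(b), the side of a cell $S$ is $o(\dist(0,S))$. So by \eqref{eqn::beurling} there is a finite $B=B(h)$ with $\omega_K(S)^b\le B$ whenever $S$ meets $K$. That is, all rates are at least $1/B$.

Fix $z$, and let $\pi(K)$ be the expected value of $T(z)$ when the process starts from $K$. It is finite, as one sees by following a fixed path of cells to $z$. If $K\subseteq K'$, then a cell adjacent to $K$ either lies in $K'$ or has at least as large a rate for $K'$. So the two processes can be coupled to remain ordered, and $\pi(K')\le\pi(K)$.

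Let $K^S$ be the cluster obtained by adding $S$ to $K$. Started from $K$, the process contains $K^S$ after a time of mean at most $B$. Therefore
\[ 0\le\pi(K)-\pi(K^S)\le B .\]
If $z\notin K$, conditioning on the first step gives
\[ \sum_S\omega_K(S)^{-b}\big(\pi(K)-\pi(K^S)\big)=1 .\]
Write $T=T(z)$ and $\bar T=\pi(K_0)$. We have $e^x-1-x\le x^2$ for $|x|\le1$. So the last two displays show that, for $|s|\le1/B$,
\[ \exp\Big(s\big(\pi(K_{t\wedge T})+t\wedge T-\bar T\big)-s^2B\,(t\wedge T)\Big)\]
is a supermartingale. Hence $s(T-\bar T)\le s^2BT+n^2$, except with probability $e^{-n^2}$. Taking $s=\pm(2B)^{-1}(1+\bar T)^{-1/2}$, we obtain
\[ |T-\bar T|\le C(1+B)\,n^2\sqrt{1+\bar T},\]
except with probability $2e^{-n^2}$.

The variable $T(z)$ depends on $z$ only through the set of at most four cells that contain it. So there are at most $R^{C}$ distinct variables $T(z)$ with $|z|\le R=2^n$. By the Borel--Cantelli lemma, the last bound holds for all of them when $n$ is large. Since $T(z)=|z|^{a/4+o(1)}$, the theorem follows.
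\end{proof}

\section{Open questions}\label{sec::questions}

\begin{question}
Do the rescaled arrival times of the $\eta_\gamma$-DBM converge to a time change of $\QLE(\gamma^2,\eta_\gamma)$? Is this $\QLE$ unique and determined by the field?
\end{question}

Our comparison loses a factor $R^{o(1)}$ in time, so it gives no information about the macroscopic shape. A first step would be to replace this factor by a constant.

\begin{question}
How many growth steps does the $\eta_\gamma$-DBM take to enclose $N$ cells?
\end{question}

If the added cells have the quantum dimension of $\SLE_\kappa$, the answer is $N^{\min(1,\kappa/8)+o(1)}$. There would then be a phase transition at $(\gamma^2,\eta)=(2,-1/8)$.

\begin{question}
Is the exponent predicted by $\QLE$ correct for DBM on the square tiling when $\eta>0$? In particular, is it correct for DLA at $\gamma=\sqrt2$?
\end{question}

For $\eta>0$ a larger cluster has smaller rates, so the comparison in Section~\ref{sec::compare} is not available.

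\end{document}
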